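\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Aspherical K\"ahler manifolds]{Aspherical K\"ahler manifolds and the solvable radical of the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any compact aspherical K\"ahler manifold. We prove that $\pi_1(X)$ has a largest abelian normal subgroup $\Lambda$, that $\Lambda$ is free of finite even rank, and that it virtually contains every solvable normal subgroup. Moreover, $X$ is a holomorphic Seifert fibre space whose typical fibre is a complex torus with fundamental group $\Lambda$. For virtually solvable $\pi_1(X)$ the base is a point, and this is the classification theorem of Baues and Cort\'es. Another consequence is the Conner--Raymond conjecture for K\"ahler manifolds.
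\end{abstract}

\maketitle

\section*{}
Baues and Cort\'es \cite[Theorem B]{BC} proved that a compact aspherical K\"ahler manifold with virtually solvable fundamental group is a quotient of $\C^n$ by a discrete group of holomorphic isometries. In this article we remove the hypothesis on the fundamental group. Whatever the group is, its solvable part turns out to be as simple as in the flat case, and to be carried by a family of complex tori which fills the manifold. Products with a torus, and Kuga families of abelian varieties over compact Shimura varieties, are the examples to keep in mind.

\subsubsection*{Outline of the paper}
Section 1 reviews earlier work and states the results which we quote. Our first theorem concerns the group alone.

\begin{thmA}
Let $\Gamma$ be the fundamental group of a compact aspherical K\"ahler manifold. Then $\Gamma$ has an abelian normal subgroup $\Lambda$ which contains all others, and $\Lambda\cong\Z^{2k}$ for some $k\geq 0$. If $N$ is a virtually solvable normal subgroup of $\Gamma$, then $N\cap\Lambda$ has finite index in $N$.
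\end{thmA}

Our main result realises $\Lambda$ geometrically. Section 2 gives a more precise form and draws consequences.

\begin{thmB}
Let $X$ be a compact aspherical K\"ahler manifold, and let $\Lambda\leq\Gamma=\pi_1(X)$ be as above. Then $X$ is a holomorphic Seifert fibre space over $\tY/(\Gamma/\Lambda)$, where $\tY$ is a contractible K\"ahler manifold. The typical fibre is a complex torus with fundamental group $\Lambda$, and $\Gamma/\Lambda$ has no infinite virtually solvable normal subgroup.
\end{thmB}

We do not assume that $X$ is projective, that $\Gamma$ is linear or residually finite, or that the canonical bundle is semiample. The proof has four steps.
\begin{enumerate}
\item[(i)] An index theorem shows that the K\"ahler class does not descend modulo an abelian normal subgroup. With the hard Lefschetz theorem this leads to Theorem A, except for the parity of the rank (section 3).
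\item[(ii)] The local system $\Lambda\otimes\C$ has a period map to a bounded domain. On a general fibre, the unitary local systems on which $\Lambda$ acts by a nontrivial character are acyclic, at least one irreducible piece of $\Lambda$ at a time (4.1).
\item[(iii)] A second use of the index theorem shows that the contraction of $c_1(X)$ with $\Lambda$ vanishes (4.2, 4.3).
\item[(iv)] For a metric of constant scalar curvature, a Bochner formula turns this vanishing into holomorphic Killing fields on the universal cover. Their orbits cover the tori (section 5).
\end{enumerate}

\section{From solvable groups to solvable normal subgroups}

\subsection{Solvable fundamental groups}
The proof in \cite{BC} reduces to the case of a homotopy torus, using results of Bieri, Arapura--Nori \cite{AN}, Benson--Gordon \cite{BG} and Hasegawa \cite{Ha}. It then shows that the Albanese map is biholomorphic; see also Catanese \cite{Ca}. Since then, Delzant \cite{De} has proved that all solvable K\"ahler groups are virtually nilpotent. Rational cohomology tori have been studied in \cite{DJLS}, and non-compact aspherical varieties with nilpotent fundamental group in \cite{Ro}. All these results need a hypothesis on the whole group or the whole cohomology ring.

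\subsection{Torus actions and torus fibrations}
If a torus acts effectively on a closed aspherical manifold, then its fundamental group injects into the centre of $\pi_1$ \cite{CR}. Conner and Raymond conjectured that, conversely, a nontrivial centre forces a circle action. Cappell, Weinberger and Yan \cite{CWY} disproved this for topological manifolds. The structure theorems of Farb--Weinberger \cite{FW} and Baues--Kamishima \cite{BK} describe aspherical manifolds whose universal cover is already known to have continuous symmetry. Han, Li, Liu and Shen \cite{HLLS} bound the dimension of a smooth torus action by $2(n-\kappa)$ on projective $n$-folds of maximal Albanese dimension.

In complex geometry, Koll\'ar \cite{Ko} obtains abelian fibrations from the Iitaka fibration when the fundamental group is generically large. Campana, Claudon and Eyssidieux \cite{CCE} obtain torus fibrations from linear representations. These fibrations are found up to finite covers and bimeromorphic maps, and they need not account for all abelian normal subgroups. We know of no earlier result which starts from an abelian normal subgroup of an arbitrary aspherical K\"ahler group and produces tori, even for the centre. Without asphericity, homotopy theory gives much less control: an Albanese map can be a homotopy fibre bundle without being a submersion \cite{CKSW}.

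Several of our devices are borrowed. Twisting by line bundles of small curvature on a covering is Gromov's idea \cite{Gr}, and Lemma \ref{index} is modelled on the vanishing of higher genera for circle actions \cite{BH}. Playing a derivation of degree $-1$ against the hard Lefschetz theorem goes back to Blanchard \cite{Bl}; see also \cite{LO}. Lemma \ref{bochner} is a version with local coefficients of an identity of Lichnerowicz \cite{Li}.

\subsection{Results used in the proofs}
We rely on the following three facts.

\subsubsection*{Harmonic bundles}
The reference is \cite[\S\S1, 2, 4]{Si}. Let $W$ be a semisimple complex local system on a compact K\"ahler manifold $X$. It has a harmonic metric, its cohomology is represented by harmonic forms, and the hard Lefschetz theorem holds. Write the flat connection as $d_0+\theta+\theta^*$, with $d_0$ unitary and $\theta$ the Higgs field. For $|\zeta|=1$ the connection $d_0+\zeta\theta+\bar\zeta\theta^*$ defines a local system $W_\zeta$, which is irreducible if $W$ is. If $a+b$ is a harmonic one-form for $W$, with $a$ of type $(1,0)$ and $b$ of type $(0,1)$, then $\zeta a+b$ is harmonic for $W_\zeta$.

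If $W\cong W_\zeta$ for some $\zeta$ which is not a root of unity, then $W=\bigoplus W^p$ is a polarised complex variation of Hodge structure. In this case $H^1(X;W)$ is the direct sum, over $p$, of the spaces of harmonic forms in $A^{1,0}(W^{p-1})\oplus A^{0,1}(W^p)$. We call such forms \emph{pure}.

\subsubsection*{Constant scalar curvature}
A compact K\"ahler manifold without rational curves has nef canonical bundle. For projective manifolds this is Mori's theorem. In general it follows from Ou \cite[Theorem 1.1]{Ou} and Cao--H\"oring \cite[Theorem 1.3]{CH}. A compact K\"ahler manifold with nef canonical bundle has a K\"ahler metric of constant scalar curvature; see \cite[Theorem 1]{SD} and \cite[Corollary 1.3]{So}, which rest on \cite{CC}. An aspherical K\"ahler manifold has no rational curves. Hence \emph{every compact aspherical K\"ahler manifold has a K\"ahler metric of constant scalar curvature.}

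\subsubsection*{Toral automorphisms}
Let $\Delta\leq \mathrm{GL}_r(\Z)$, $r\ge 2$, have connected semisimple Zariski closure and act irreducibly on $\Q^r$. Let $V_0\subset\R^r$ be the sum of the subrepresentations on which $\Delta$ acts with compact closure. Then \emph{every $\Delta$-orbit in $\R^r/\Z^r$ is dense or lies in the image of $V_0+\Q^r$.} This is due to Guivarc'h--Starkov \cite{GS} and Muchnik \cite{Mu}. We use the form given in \cite[Corollary 1.3]{HS}.

\section{The structure of aspherical K\"ahler manifolds}

From now on $X$ is a compact connected aspherical K\"ahler manifold of dimension $n$, with universal cover $\tX$ and fundamental group $\Gamma$. We fix a K\"ahler form $\omega$ of constant scalar curvature, and we identify the cohomology of $X$ with that of $\Gamma$.

\subsection{The Seifert fibration}
Theorem B is implied by Theorem A and the following statement.

\begin{thm}\label{main}
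The action of $\Lambda$ on $\tX$ extends to a free and proper action of the vector group $T=\Lambda\otimes\R$ by holomorphic isometries. This action is normalised by $\Gamma$, and its orbits are complex submanifolds. The quotient $\tY=\tX/T$ is a contractible K\"ahler manifold, on which $\Gamma/\Lambda$ acts holomorphically, properly discontinuously and cocompactly. The map $\tX/\Lambda\to\tY$ is a proper holomorphic submersion whose fibres are complex tori.
\end{thm}

The fibres of $X\to\tY/(\Gamma/\Lambda)$ are thus quotients of these tori by finite groups which act freely.

\subsection{Consequences}
We first recover the theorem of \cite{BC}.

\begin{corollary}
If $\Gamma$ is virtually solvable, then $X$ is a quotient of $\C^n$ by a discrete group of holomorphic isometries.
\end{corollary}
\begin{proof}
By Theorem A the group $\Gamma/\Lambda$ is finite. So $\tY$ is a closed contractible manifold, hence a point. Then $\tX$ is a vector group with a translation invariant K\"ahler structure.
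\end{proof}

The Conner--Raymond conjecture holds for K\"ahler manifolds, in a holomorphic form.

\begin{corollary}
The complex torus $\Aut^0(X)$ has fundamental group equal to the centre $Z(\Gamma)$. In particular, $Z(\Gamma)$ is free abelian of finite even rank.
\end{corollary}
\begin{proof}
Since $X$ has no rational curves, $\Aut^0(X)$ is a compact complex torus \cite{Fu}. Its real dimension is at most $\rk Z(\Gamma)$ by \cite{CR}. The centre is the group of $\Gamma$-invariants of $\Lambda$. So $Z(\Gamma)\otimes\R\subset T$ commutes with $\Gamma$, and the torus $(Z(\Gamma)\otimes\R)/Z(\Gamma)$ acts effectively and holomorphically on $X$. It is therefore all of $\Aut^0(X)$.
\end{proof}

\begin{corollary}\label{kod}
The Kodaira dimension satisfies $\kappa(X)\le n-\frac12\rk\Lambda$, with equality if $K_X$ is semiample. If $X$ is of general type, then $\Gamma$ has no nontrivial virtually solvable normal subgroup.
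\end{corollary}
\begin{proof}
The general fibre of the Seifert fibration has Kodaira dimension zero. So the inequality is the easy addition formula \cite[Theorem 5.11]{Ue}. The last assertion follows from it and from Theorem A, since $\Gamma$ is torsion-free.

Let $K_X$ be semiample, and let $F$ be a general fibre of the Iitaka fibration. Then $c_1(F)=0$, so $\pi_1(F)$ is virtually abelian by the Beauville--Bogomolov theorem. Its image $N$ in $\Gamma$ is normal. The class of $\omega$ comes from $\Gamma$ and $\int_F\omega^{\dim F}>0$. Hence $H^{2\dim F}(N;\R)\ne0$, and $N$ has rank at least $2(n-\kappa(X))$. Now apply Theorem A.
\end{proof}

A proof of the abundance conjecture for projective varieties has been announced in \cite{OA}. We do not use it. If it is granted, Corollary \ref{kod} computes the Kodaira dimension of every aspherical projective manifold from its fundamental group.

Elementary amenable subgroups of $\Gamma$ are virtually solvable \cite{HL}, so our results cover them. We leave one question open: \emph{does Theorem A hold for all amenable normal subgroups?}

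The remaining sections prove Theorem A and Theorem \ref{main}.

\section{Abelian normal subgroups}

\subsection{Almost flat bundles}
Let $M$ be a compact connected K\"ahler manifold of dimension $m$, with a homomorphism from $\pi_1(M)$ to a countable group $G$. A unitary representation $\pi$ of $G$ defines a flat Hilbert bundle on $M$. Its smooth forms compute $H^*(M;\pi)$. Let $D_\pi=\bar\partial+\bar\partial^*$ act on the $L^2$ forms of all bidegrees. By the K\"ahler identities, $2D_\pi^2$ is the Hodge Laplacian. If $D_\pi$ is invertible, then the de Rham and Dolbeault complexes of smooth forms are exact. If $D_\pi$ has a kernel, then $H^*(M;\pi)\neq0$.

More generally, let $\widehat G$ be a central extension of $G$ by $\R$. The flat $G$-bundle lifts to a principal $\widehat G$-bundle, on which we fix a connection. Its curvature is a real two-form which represents, up to sign, the class of the extension. A unitary representation of $\widehat G$ has \emph{level} $t$ if each $x\in\R$ acts by $e^{2\pi itx}$. Such a representation $\pi$ again defines an operator $D_\pi$.

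\begin{lemma}\label{limit}
Let $\pi_j$ be representations of levels $t_j\to0$ such that no $D_{\pi_j}$ is invertible. Then their ultraproduct $\pi$, along any free ultrafilter, is a unitary representation of $G$ with $H^*(M;\pi)\ne0$.
\end{lemma}
\begin{proof}
Choose a form $\psi_j$ of norm one in the spectral subspace of $D_{\pi_j}$ for $[-1/j,1/j]$. In a local trivialisation of the principal bundle, $D_{\pi_j}$ is the untwisted operator plus $t_j$ times a fixed term of order zero. So the elliptic estimates hold with constants independent of $j$. Hence the $\psi_j$ are bounded, and $D_{\pi_j}\psi_j\to0$, in every $C^l$-norm. The group $\R$ acts trivially in $\pi$. The pointwise classes of $(\psi_j)$ define a smooth $\pi$-valued form of norm one in the kernel of $D_\pi$.
\end{proof}

\begin{lemma}\label{index}
Let $N'\subsetneq N$ be normal subgroups of $G$ with $N/N'$ finite. Assume that $H^*(M;\pi)=0$ for every unitary representation $\pi$ of $G/N'$ without nonzero $N$-fixed vectors. Then $m\ge1$, and for all $\xi\in H^2(G/N;\R)$,
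\[
\int_M\xi^m=\int_Mc_1(M)\,\xi^{m-1}=0 .
\]
\end{lemma}
\begin{proof}
Let $\widehat G$ be the pull-back of the extension of $G/N$ defined by $\xi$. Then $N$ and $N'$ lift to normal subgroups of $\widehat G$. For $K=N,N'$, let $\lambda_t^K$ be the representation of level $t$ induced from $\R\times K$. Consider $D$ as an operator from even to odd $(0,*)$-forms with values in $\lambda_t^K$. By the $L^2$-index theorem for projective actions (\cite{At}, \cite[\S2.3]{Gr}), its von Neumann index over $G/K$ is
\[
P(t)=\int_M\mathrm{Td}(M)\,e^{\pm t\xi}.
\]
The $N$-fixed part of $\lambda_t^{N'}$ is $\lambda_t^N$. Measuring it over $G/N'$ instead of $G/N$ divides all dimensions by $|N:N'|$. So the index on the orthogonal complement $\pi_t$ is $(1-|N:N'|^{-1})P(t)$.

If $P\neq0$, then $D_{\pi_t}$ has a kernel for all small $t\ne0$. An ultraproduct of the $\pi_t$, with $t\to0$, is trivial on $N'$, and the average over $N/N'$ vanishes on it. By Lemma \ref{limit} this contradicts the assumption. So $P=0$. In particular $m\geq1$, and the two top coefficients of $P$ give the claim.
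\end{proof}

\subsection{Contraction}
Let $A$ be a torsion-free abelian normal subgroup of finite rank in a group $H$, and put $V=A\otimes\Q$. Let $W$ be a $\Q[H/A]$-module. The endomorphism $(a,h)\mapsto(2a,h)$ of $A\rtimes H$ acts by $2^q$ on the $q$-th row of the Hochschild--Serre spectral sequence. Its eigenspaces therefore give a multiplicative decomposition
\[
H^l(A\rtimes H;W)=\bigoplus\nolimits_q H^{l-q}\big(H;\textstyle\bigwedge^qV^*\otimes W\big).
\]
Let $\mu:A\rtimes H\to H$ be the homomorphism $(a,h)\mapsto ah$. The component of $\mu^*$ with $q=0$ is the identity. The component with $q=1$ is the \emph{contraction}
\[
\iota:H^l(H;W)\to H^{l-1}(H;V^*\otimes W).
\]
It is a graded derivation for the cup product, and it is natural in the pair $(H,A)$. In degree one it is the restriction to $A$. For $\xi\in H^2(H;\R)$, the restriction of $\iota\xi$ to $A$ is the alternating form $\xi|_A$.

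We also note that \emph{if $\xi\in H^2(H;\R)$ and $\iota\xi=0$, then $\xi$ comes from $H/A$.} Indeed, $\mu$ maps the spectral sequence of $A\to H\to H/A$ to that of $A\to A\rtimes H\to H$. On $E^{0,2}$ and $E^{1,1}$ this map is an inflation in degree $0$ or $1$, so it is injective. Hence $\xi$ vanishes in $E^{0,2}_\infty$ and in $E_\infty^{1,1}$.

Now let $H=\Gamma$. Abelian subgroups of $\Gamma$ are torsion-free of rank at most $2n$. Let $x\in H^1(X;V_\C)$ and $c\in H^{2n}(X;\C)$. We apply $\iota$ to $x\cup c=0$ and use the pairing $\langle\,\cdot\,\rangle$ of $V$ with $V^*$. This gives
\[
\int_X\langle x\cup\iota c\rangle=\tr(x|_A)\int_Xc,
\]
where $x|_A$ is viewed as an endomorphism of $V_\C$. Let $\rho$ be the Ricci form. Its trace is the constant $s=n\int\rho\,\omega^{n-1}/\int\omega^n$. The choices $c=\omega^n$ and $c=\rho\,\omega^{n-1}$ yield
\begin{align}
n\int_X\langle x\cup\iota\omega\rangle\,\omega^{n-1}&=\tr(x|_A)\int_X\omega^n,\label{tr1}\\
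\int_X\langle x\cup\iota\omega\rangle\big(s\,\omega^{n-1}-(n-1)\rho\,\omega^{n-2}\big)&=\int_X\langle x\cup\iota\rho\rangle\,\omega^{n-1}.\label{tr2}
\end{align}

\subsection{Splitting and finite generation}

\begin{pro}\label{split}
Let $A$ be an abelian normal subgroup of $\Gamma$. Then $A$ is finitely generated, the $\Gamma$-module $V=A\otimes\Q$ is semisimple, and there is a cocycle $u:\Gamma\to V$ whose restriction to $A$ is the inclusion.
\end{pro}
\begin{proof}
In the first two steps we assume that $V$ is irreducible, of dimension $r$, and that $A$ is finitely generated as a $\Z\Gamma$-module. Since $\Gamma$ is finitely generated, $A\subset\Z[1/n_0]^r$ for some integer $n_0$.

\emph{Step 1: the cocycle.} For a prime $\ell\nmid n_0$, the group $A/\ell A$ is finite and nontrivial. Let $\pi$ be a unitary representation of $\Gamma/\ell A$ without nonzero $A$-fixed vectors. It is a finite sum of eigenspaces for nontrivial characters of $A$. So $H^*(A;\pi)=0$, and therefore $H^*(X;\pi)=0$. By Lemma \ref{index}, the class of $\omega$ does not come from $\Gamma/A$. Hence $\iota\omega\ne0$.

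By the hard Lefschetz theorem and Poincar\'e duality, the left side of \eqref{tr1} is nonzero for some $x$. So the restriction $H^1(\Gamma;V)\to\mathrm{End}_\Gamma(V)$ is nonzero. It is linear over the division ring $\mathrm{End}_\Gamma(V)$, hence onto. This gives $u$.

\emph{Step 2: finite generation.} The values of $u$ lie in a finitely generated $\Z\Gamma$-module $A'$ with $A\subset A'\subset V$. The quotient $A'/A$ has finite exponent and $A$ has finite rank, so $A'/A$ is finite. Thus $\Gamma_0=u^{-1}(A)$ is a subgroup of finite index in $\Gamma$, and $\Gamma_0=A\rtimes Q$ with $Q=u^{-1}(0)$. Being a retract of $\Gamma_0$, the group $Q$ is of type $FP_\infty$ and has finite cohomological dimension $d$.

For a prime field $\F$ put $r_\F=\dim A\otimes\F$. Poincar\'e duality gives
\[
H^i(\Gamma_0;\F Q)\cong H_{2n-i}(A;\F)=\textstyle\bigwedge^{2n-i}(A\otimes\F).
\]
This is nonzero exactly for $2n-r_\F\le i\le2n$. In the Hochschild--Serre spectral sequence, $E_2^{p,q}$ is a sum of $\binom{r_\F}{q}$ copies of $H^p(Q;\F Q)$. The lowest and the highest corner survive. It follows that
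\begin{equation}\label{conc}
H^p(Q;\F Q)\neq0\quad\text{if and only if}\quad p=2n-r_\F .
\end{equation}
The module $L=H^d(Q;\Z Q)$ is nonzero and finitely generated. If $L\otimes\Q=0$, then $L$ has finite exponent, so for some prime $\ell$ both $L/\ell L$ and the $\ell$-torsion of $L$ are nonzero. By universal coefficients, $H^*(Q;\F_\ell Q)$ is then nonzero in the degrees $d$ and $d-1$, contrary to \eqref{conc}. So $d=2n-r$, and \eqref{conc} gives $\dim A/\ell A\ge r$ for all primes $\ell$. Lifts of a basis of $A/\ell A$ therefore generate $A\otimes\Z_{(\ell)}$. Applied to the primes dividing $n_0$, this bounds the denominators in $A$. So $A$ is finitely generated.

\emph{Step 3: the general case.} We use induction on the rank. Let $V_1\subset V$ be irreducible, and let $A_1$ be the normal closure of a nonzero element of $A\cap V_1$. Steps 1 and 2 apply to $A_1$ and give a cocycle $u_1:\Gamma\to V_1$. Its restriction to $A$ is an equivariant homomorphism which is the identity on $A_1$. Its image is finitely generated, as it lies in a finite extension of $A_1$. Its kernel $A_2$ is normal of smaller rank, and $V=V_1\oplus(A_2\otimes\Q)$. By induction, $A$ is finitely generated, $V$ is semisimple, and there is a cocycle $u_2$ for $A_2$. The restriction of $u_1+u_2$ to $A$ defines a unipotent automorphism of the module $V$. Composing with its inverse gives $u$.
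\end{proof}

\subsection{The Hodge structure}
Let $A$ and $V$ be as in Proposition \ref{split}.

\begin{pro}\label{hodge}
Every irreducible summand $W$ of $V_\C$ has a flat nondegenerate Hermitian form, and one of the following holds.
\begin{enumerate}
\item[(a)] The form is definite.
\item[(b)] The form is indefinite and polarises a variation of Hodge structure $W=W^0\oplus W^1$ with two nonzero pieces. Let $E=W^*=E^0\oplus E^1$, where $E^1$ is the annihilator of $W^1$. Then the harmonic form representing $\iota\omega|_W\in H^1(X;E)$ lies in $A^{1,0}(E^0)\oplus A^{0,1}(E^1)$.
\end{enumerate}
The Zariski closure of the image of $\Gamma$ in $\mathrm{GL}(V)$ has semisimple identity component.
\end{pro}
\begin{proof}
Let $a+b$ be the harmonic form which represents the $W$-component of $u$. Then $\zeta a+b$ defines a nonzero class in $H^1(\Gamma;W_\zeta)$. By Clifford's theorem $A$ acts semisimply on $W_\zeta$, and its fixed space is zero or everything. In the first case all cohomology would vanish, so $A$ acts trivially. The class of $\zeta a+b$ thus restricts to an equivariant homomorphism $A\to W_\zeta$. This depends continuously on $\zeta$, so it is nonzero for $\zeta$ near $1$. For such $\zeta$, the module $W_\zeta$ is one of the finitely many summands of $V_\C$. Hence $W_\zeta\cong W_{\zeta'}$ for some $\zeta,\zeta'$ whose ratio is not a root of unity. By 1.3, $W$ is a variation of Hodge structure.

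Let $x\in H^1(X;W)$ with $x|_A\neq0$. Then $x|_A:V_\C\to W$ is onto. So the power $x^{\rk W}\in H^{\rk W}(X;\det W)$ is nonzero, since its restriction to $A$ is. Consequently no form representing $x$ takes its values in a proper subbundle of $W$. Some pure class has nonzero restriction to $A$. Hence $W$ has at most two Hodge pieces, and they are adjacent.

If there is one piece, we are in case (a). If there are two, the pure classes in $A^{1,0}(W^1)$ and $A^{0,1}(W^0)$ restrict to zero on $A$. By \eqref{tr1} they are orthogonal to $\iota\omega|_W$ under the Lefschetz pairing. This pairing is perfect and respects types. So $\iota\omega|_W$ has no component in $A^{0,1}(E^0)$ or in $A^{1,0}(E^1)$, which proves (b).

For the last assertion we pass to a finite cover and assume that the Zariski closure is connected. It is reductive, as $V$ is semisimple. Each character $\det W$ has modulus one. Its values are algebraic integers, and its Galois conjugates are characters of the same kind. By Kronecker's theorem $\det W$ has finite order. So the centre, which acts on each $W$ by scalars, is finite.
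\end{proof}

\begin{proof}[Proof of Theorem A, except for the parity of the rank]
Let $N$ be a nilpotent normal subgroup with centre $A$, and let $u$ be the cocycle for $A$. Then $u|_N$ is a homomorphism whose kernel meets the centre trivially. So it is injective, and $N$ is abelian. The product of two abelian normal subgroups is nilpotent, hence abelian. Thus the union $\Lambda$ of all abelian normal subgroups is one itself. It is finitely generated by Proposition \ref{split}.

Now let $u$ be the cocycle for $\Lambda$, and let $N$ be normal and virtually solvable. By the last assertion of Proposition \ref{hodge}, $N$ acts on $\Lambda$ through a finite group. Let $N_0\leq N$ be the kernel of this action. Then $u|_{N_0}$ is an equivariant homomorphism. Its kernel is a torsion-free, virtually solvable, normal subgroup of $\Gamma$ which meets $\Lambda$ trivially. If it were nontrivial, it would contain a nontrivial characteristic abelian subgroup, and this would lie in $\Lambda$. So $N_0$ embeds in $\Lambda\otimes\Q$. It is therefore abelian, and $N_0\subset\Lambda$.
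\end{proof}

\section{The first Chern class}

The aim of this section is the following vanishing theorem.

\begin{thm}\label{chern}
The contraction of $c_1(X)$ with $\Lambda$ vanishes in $H^1(X;(\Lambda\otimes\Q)^*)$.
\end{thm}

Pull-back to a finite cover is injective on cohomology. So we may assume that the image of $\Gamma$ in $\mathrm{GL}(\Lambda\otimes\Q)$ has connected Zariski closure, and we may treat each irreducible summand separately. In 4.1 and 4.2 we therefore fix a normal subgroup $A\cong\Z^r$ such that $V=A\otimes\Q$ is irreducible and the Zariski closure of $\Gamma$ in $\mathrm{GL}(V)$ is connected and semisimple. Let $C$ be the centraliser of $A$ in $\Gamma$. Either $C=\Gamma$ and $r=1$, or $\Gamma/C$ is infinite.

\subsection{The fibres of the period map}
Decompose $V_\C$ into irreducible summands. For an indefinite summand $W$, the subspaces $W^1_x$ define a holomorphic map from $\tX$ to the bounded symmetric domain of the unitary group of $W$. The product of these maps is a holomorphic map
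\[
w=(w_1,\dots,w_\nu):X_C=\tX/C\longrightarrow\mathcal B\subset\C^\nu
\]
to a bounded domain. The group $\Gamma/C$ preserves the lattice $A$, so it is discrete in the product of the unitary groups of all summands. It therefore acts properly on $\mathcal B$. As it acts cocompactly on $X_C$, the map $w$ is proper.

Let $X_C\to S\to\mathcal B$ be the Stein factorisation. Let $S^\circ$ be the set of smooth points of $S$ at which $S\to\mathcal B$ is an immersion and over which $X_C\to S$ is a submersion. It is the complement of a proper analytic subset, so it is connected, and it is $\Gamma$-invariant. Let $M$ be a fibre over $S^\circ$, of dimension $m$. It is a compact K\"ahler manifold with trivial normal bundle, and it comes with a homomorphism $\pi_1(M)\to C$. If $C=\Gamma$, then $M=X$.

\begin{pro}\label{fibre}
Let $\pi$ be a unitary representation of $C$ in which $A$ acts by a nontrivial character. Then $H^*(M;\pi)=0$.
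\end{pro}
\begin{proof}
Let $\widehat A$ be the torus of unitary characters of $A$. Let $\Sigma\subset\widehat A$ consist of those $\chi$ for which some $\pi$ with $\pi|_A=\chi$ has $H^*(M;\pi)\neq0$. This set is closed by Lemma \ref{limit}. It is $\Gamma$-invariant, because $\gamma M$ is isotopic to $M$ in $X_C$ for all $\gamma\in\Gamma$. We claim:
\begin{equation}\label{avoid}
\text{if }1\notin\overline{\Gamma\chi},\text{ then }\chi\notin\Sigma .
\end{equation}

Let $\chi$ be such a character and let $\pi|_A=\chi$. Put $\Pi=\mathrm{Ind}_C^\Gamma\pi$. For a basis $(a_i)$ of $A$, the element $e=\sum(a_i^{-1}-1)(a_i-1)$ of $\Z A$ acts on $\Pi$ as a positive invertible operator. The same holds on every ultrapower $\Pi'$ of $\Pi$. Since $e$ lies in the augmentation ideal, it also annihilates $H^*(A;\Pi')$. Hence $H^*(A;\Pi')=0$, and so $H^*(X;\Pi')=0$. By Lemma \ref{limit}, the operator $D_\Pi$ on $X$ is invertible.

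Thus for each $p$ the Dolbeault complex $\mathcal A^{p,\bullet}$ of smooth $\Pi$-valued forms on $X$ is exact. Its elements are the smooth $\pi$-valued forms on $X_C$ all of whose covariant derivatives are square integrable. The functions $w_i$ are bounded, and by the Cauchy estimates so are their derivatives. So they act on $\mathcal A^{p,\bullet}$ by commuting chain maps.

Put $c=w(M)$. Let $\mathcal K$ be the Koszul complex of the functions $w_i-c_i$ on the sheaf $\Omega^p_{X_C}(\pi)$ of $\pi$-valued holomorphic $p$-forms. Its cohomology sheaves are supported on the compact set $w^{-1}(c)$. So the natural map
\[
\mathbb H^*_c(X_C;\mathcal K)\to\mathbb H^*(X_C;\mathcal K)
\]
is an isomorphism. On Dolbeault resolutions, this map is the inclusion of the compactly supported forms into all smooth forms. It therefore factors through the Koszul complex of the $w_i-c_i$ on $\mathcal A^{p,\bullet}$. That complex is exact, because $\mathcal A^{p,\bullet}$ is. We conclude that $\mathbb H^*(X_C;\mathcal K)=0$.

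Now $M$ is a connected component of $w^{-1}(c)$. Near $M$, some $n-m$ of the functions $w_i-c_i$ define a submersion which cuts out $M$, and the others lie in the ideal which these generate. So near $M$ the complex $\mathcal K$ is quasi-isomorphic to a direct sum of shifts of $\Omega^p_{X_C}(\pi)|_M$. Hence this sheaf has no cohomology. It is filtered, with one graded piece $\Omega^p_M(\pi)$ and the others sums of copies of $\Omega_M^q(\pi)$, $q<p$. By induction on $p$, all $\Omega_M^p(\pi)$ have no cohomology. So $H^*(M;\pi)=0$, which proves \eqref{avoid}.

If $C=\Gamma$, we are done. Otherwise we apply the last result of 1.3 to $\widehat A=\R^r/\Z^r$, which we now write additively. By \eqref{avoid}, $\Sigma$ contains no nonzero torsion point. As $\Sigma$ is closed and invariant, it contains no dense orbit. So each $\chi\in\Sigma$ is a sum $v+\tau$ with $v\in V_0$ and $\tau$ of some finite order $l$. On $V_0\times\widehat A[l]$ the group $\Gamma$ acts with compact closure $K$, and $\overline{\Gamma\chi}$ is the image of the orbit $K(v,\tau)$. The preimage of $0$ in $V_0\times\widehat A[l]$ is closed and $\Gamma$-invariant, hence $K$-invariant. By \eqref{avoid} it meets $K(v,\tau)$. So it contains $(v,\tau)$, and $\chi$ is trivial.
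\end{proof}

\subsection{Two identities on the fibre}
We write $c_1=c_1(X)$, and we restrict classes from $\Gamma$ to $C$ and to $M$ without change of notation. Note that $c_1|_M=c_1(M)$. For $z\in A$, evaluating $\iota$ at $z$ gives a derivation $\iota_z$ of $H^*(C;\R)$.

\begin{lemma}\label{restr}
We have $c_1|_A=0$. If $C=\Gamma$, then $\iota c_1=0$.
\end{lemma}
\begin{proof}
Let $z\in A$ be nonzero, and let $\pi$ be a unitary representation of $C$ with $\pi(z)=-1$. We claim that $D_\pi$ is invertible on $M$. As $A$ is central in $C$, the spectral subspaces of $\pi|_A$ are subrepresentations. If $D_\pi$ were not invertible, repeated subdivision would give Borel sets in $\widehat A$, shrinking to a character $\chi$ with $\chi(z)=-1$, on whose spectral subspaces $D_\pi$ is not invertible. Lemma \ref{limit} would then contradict Proposition \ref{fibre}.

So Lemma \ref{index} applies to $G=C$, $N=\Z z$ and $N'=2\Z z$. By 3.2, it shows that $m\geq1$ and that
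\begin{equation}\label{van}
\int_M\xi^m=\int_Mc_1\,\xi^{m-1}=0\qquad\text{for all }\xi\in H^2(C;\R)\text{ with }\iota_z\xi=0 .
\end{equation}
Let $\beta\in H^1(C;\R)$ with $\beta(z)=1$. Such classes exist by Proposition \ref{split}. Both
\[
\eta=\omega-\beta\,\iota_z\omega\qquad\text{and}\qquad c'=c_1-\beta\,\iota_zc_1
\]
are annihilated by $\iota_z$. We apply \eqref{van} to $\eta+tc'$ and find that
\[
\int_M\eta^m=\int_Mc'\eta^{m-1}=\int_Mc_1\eta^{m-1}=0.
\]
Since $\beta^2=0$, this means that
\begin{align}
m\int_M\beta\,\iota_z\omega\;\omega^{m-1}&=\beta(z)\int_M\omega^m,\label{id1}\\
\int_M\beta\,\iota_zc_1\;\omega^{m-1}&=0.\label{id2}
\end{align}
By linearity both identities hold for all $\beta\in H^1(C;\R)$ and all $z\in A$.

Take $\beta=\iota_{z'}c_1$ in \eqref{id1}. The left side vanishes by \eqref{id2}, applied to $z'$ and the class $\iota_z\omega$. So $c_1(z',z)=0$. If $C=\Gamma$, then $M=X$, and \eqref{id2} with the hard Lefschetz theorem gives $\iota_zc_1=0$.
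\end{proof}

\subsection{A Bochner formula}
In the next lemma $A$ is any abelian normal subgroup of $\Gamma$, and $W$ is an irreducible summand of $A\otimes\C$. Let $h$ be the flat Hermitian form on $E=W^*$. We take $h$ positive in case (a) of Proposition \ref{hodge}. In case (b) we take it positive on $E^1$ and negative on $E^0$. It defines a flat antilinear isomorphism $E\to W$, which we denote by $y\mapsto y^\dagger$.

Let $\nabla=\nabla'+\nabla''$ be the Levi-Civita connection coupled with the flat connection of $E$, decomposed by type. For closed $E$-valued one-forms $y=a+b$ and $y'=a'+b'$, with $a,a'$ of type $(1,0)$, put
\[
q(y,y')=\int_X\big(h(\nabla''b,\nabla''b')-h(\nabla'a,\nabla'a')\big)\,\omega^n .
\]
Let $\varphi$ be the harmonic form representing $\iota\omega|_W$, and let $\psi=\iota\rho|_W\in H^1(X;E)$.

\begin{lemma}\label{bochner}
For every closed $E$-valued one-form $y$,
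\[
q(\varphi,y)=-ni\int_X\langle y^\dagger\cup\psi\rangle\,\omega^{n-1}.
\]
If $h$ is indefinite and $q(\varphi,\varphi)=0$, then $\nabla'\varphi^{1,0}=0$ and $\nabla''\varphi^{0,1}=0$.
\end{lemma}
\begin{proof}
Let $y$ and $y'$ be closed. Locally $y=dH$. So $\nabla'a$ and $\nabla''b$ are symmetric, and $a$ and $b$ have the same divergence $f=\sum_jH_{j\bar j}$. Define $f'$ in the same way for $y'$. We integrate by parts twice and commute the derivatives. Since $E$ and $h$ are flat, only the Ricci curvature appears:
\begin{align*}
\int_Xh(\nabla''b,\nabla''b')\,\omega^n&=\int_X\big(h(f,f')-\mathrm{Ric}(b,b')\big)\,\omega^n,\\
\int_Xh(\nabla'a,\nabla'a')\,\omega^n&=\int_X\big(h(f,f')-\mathrm{Ric}(a,a')\big)\,\omega^n .
\end{align*}
Here $\mathrm{Ric}$ includes contraction with $h$.

Let $\tau$ be the $(1,1)$-part of the closed two-form $i\,h(y\wedge y')$. Its pointwise product with the Ricci form is $(\tau,\rho)=\mathrm{Ric}(a,a')-\mathrm{Ric}(b,b')$. Moreover,
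\[
n\,\tau\wedge\omega^{n-1}=(\tr\tau)\,\omega^n,\qquad n(n-1)\,\tau\wedge\rho\wedge\omega^{n-2}=\big(s\tr\tau-(\tau,\rho)\big)\,\omega^n .
\]
Subtracting the two integral formulas therefore gives
\[
q(y,y')=ni\int_Xh(y\wedge y')\wedge\big(s\,\omega^{n-1}-(n-1)\rho\wedge\omega^{n-2}\big).
\]
As $s$ is constant, the right side depends only on cohomology classes. The first assertion now follows from \eqref{tr2}.

Let $h$ be indefinite. By Proposition \ref{hodge}, $\varphi^{0,1}$ takes values in $E^1$ and $\varphi^{1,0}$ takes values in $E^0$. The operator $\nabla''$ preserves $E^1$, and $\nabla'$ preserves $E^0$. So both terms of $q(\varphi,\varphi)$ are squared norms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chern}]
Let $A$ be as in 4.1. By Lemma \ref{restr} we may assume that $\Gamma/C$ is infinite. Then $V_\C$ has an indefinite summand $W$, since otherwise $\Gamma/C$ would be discrete in a compact group.

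We have $[\rho]=2\pi c_1$ and $c_1|_A=0$. So $\psi$ and $\psi^\dagger$ restrict to zero on $A$. By \eqref{tr1}, $\int\langle\psi^\dagger\cup\varphi\rangle\omega^{n-1}=0$. Taking complex conjugates and using Lemma \ref{bochner}, we get $q(\varphi,\varphi)=0$. The second part of that lemma then shows that $q(\varphi,y)=0$ for all $y$. By its first part and the hard Lefschetz theorem, $\psi=0$.

Thus the rational class $\iota c_1$ vanishes on $W$, and hence on all Galois conjugates of $W$. These span $V_\C$, because $V$ is irreducible. So $\iota c_1=0$.
\end{proof}

\section{The torus action}

Let $\mathcal G$ be the Lie group of holomorphic isometries of $\tX$. It acts properly, and $\Gamma$ is a cocompact lattice in it. Put $V=\Lambda\otimes\R$, and let $C$ now be the centraliser of $\Lambda$ in $\Gamma$. We \emph{define} $T$ to be the identity component of the centraliser of $C$ in $\mathcal G$. It is normalised by $\Gamma$. Let $\mathfrak t$ be its Lie algebra.

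\subsection{The group $T$}
The first lemma is well known; compare \cite{CR,FW,BK}.

\begin{lemma}\label{compact}
A compact subgroup $K\leq\mathcal G$ which is normalised by $\Gamma$ is trivial.
\end{lemma}
\begin{proof}
The orbits of $K$ have bounded diameter, as $\Gamma$ is cocompact. Suppose that $g\in K$ has prime order $\ell$. Triangulate $\tX/\langle g\rangle$ by simplices of bounded diameter. Since $\tX$ is uniformly contractible, induction over the skeleta gives a map $\tX/\langle g\rangle\to\tX$ whose composite with the projection is at bounded distance from the identity. This composite is properly homotopic to the identity, so it has degree one. But $g$ preserves the orientation, so the degree is divisible by $\ell$. This is a contradiction.
\end{proof}

\begin{lemma}\label{vector}
The group $T$ is a vector group, and $\Gamma\cap T$ is a lattice in $T$ which is contained in $\Lambda$.
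\end{lemma}
\begin{proof}
Choose a finite set $F\subset C$ whose centraliser $Z_{\mathcal G}(F)$ has identity component $T$. By Selberg's lemma \cite[Lemma 1.14]{Ra}, $\Gamma\cap Z_{\mathcal G}(F)$ is cocompact in $Z_{\mathcal G}(F)$. So $\Gamma\cap T$ is cocompact in $T$.

The group $\Gamma\cap T$ centralises $\Lambda\subset C$. So it lies in $C$, and it is therefore central in $T$. Being abelian and normal in $\Gamma$, it lies in $\Lambda$. Since $T/(\Gamma\cap T)$ is a compact Lie group, $[T,T]$ is compact by Weyl's theorem. By Lemma \ref{compact}, $T$ is abelian and its maximal compact subgroup is trivial.
\end{proof}

\subsection{Killing fields}
Let $\varphi$ be the harmonic $V_\C^*$-valued form which represents $\iota\omega$. It assigns to each $v\in V_\C$ a closed one-form $\varphi_v$ on $\tX$, and this assignment is $\Gamma$-equivariant. In particular, each $\varphi_v$ is $C$-invariant.

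The map $v\mapsto\varphi_v$ is injective. Indeed, its kernel $U$ is a submodule on which $\iota\omega$ vanishes. If $x$ is the $U$-component of the cocycle $u$, then \eqref{tr1} reads $\dim U=0$.

Recall that the $\omega$-dual of a closed one-form $\alpha$ is a complex linear combination of holomorphic Killing fields if $\nabla\alpha$ has type $(1,1)$. Such fields are complete. If $\alpha$ is also $C$-invariant, then its dual lies in $\mathfrak t_\C$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $W$ be an irreducible summand of $V_\C$, and write $\varphi|_W=a+b$. By Theorem \ref{chern} and Lemma \ref{bochner}, $q(\varphi|_W,y)=0$ for all closed $y$. If $W$ is indefinite, the same lemma gives $\nabla'a=0=\nabla''b$. If $W$ is definite, then $a$ and $b$ are closed. The choices $y=a$ and $y=b$ then give the same conclusion.

So the duals of the forms $\varphi_v$ lie in $\mathfrak t_\C$. For $v$ in a definite summand, so do the duals of $\varphi_v^{1,0}$ and $\varphi_v^{0,1}$. With Lemma \ref{vector} we obtain
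\[
\rk\Lambda=\dim V\le\dim T=\rk(\Gamma\cap T)\le\rk\Lambda .
\]
Hence the duals of the $\varphi_v$ fill out $\mathfrak t_\C$, and $\Gamma\cap T$ has finite index in $\Lambda$. The group $\Lambda T$ is abelian, so it is the product of $T$ and a finite group. The finite factor is characteristic, hence trivial by Lemma \ref{compact}. Thus $\Lambda$ is a lattice in $T$, and $T=\Lambda\otimes\R$. The action of $T$ is proper. It is free, because $T$ has no nontrivial compact subgroups.

The complexified tangent space of the orbit through $x\in\tX$ is $\omega$-dual to
\[
P_x=\{\varphi_v(x):v\in V_\C\}.
\]
This space contains the $(1,0)$-part of each of its elements. For $v$ in a definite summand, this holds because the dual of $\varphi_v^{1,0}$ lies in $\mathfrak t_\C$. For $v$ in an indefinite summand $W$, Proposition \ref{hodge} shows that $\varphi_v^{1,0}(x)=\varphi_{v'}(x)$, where $v'$ is the component of $v$ in $W^0_x$. So the orbits are complex submanifolds, of some dimension $k$. In particular $\rk\Lambda=2k$, which completes the proof of Theorem A.

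The $(1,0)$-parts of the fields in $\mathfrak t$ are holomorphic, and they span the tangent spaces of the orbits. So the orbits form a holomorphic foliation. As the action is free and proper, $\tY=\tX/T$ is a complex manifold and $\tX\to\tY$ is a holomorphic submersion. This map is a principal $\R^{2k}$-bundle, so $\tY$ is contractible.

The fibres of $\tX/\Lambda\to\tY$ are copies of $T/\Lambda$ with a translation invariant complex structure. So they are complex tori. The map is proper and equivariant, and therefore $\Gamma/\Lambda$ acts properly discontinuously and cocompactly on $\tY$. Finally, integrating $\omega^{k+1}$ over the fibres gives an invariant K\"ahler form on $\tY$.
\end{proof}

\end{document}
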